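\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amscd,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{exa}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\normalfont(\roman{enumi})}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\C}{\mathcal C}
\newcommand{\Hb}{\mathcal H}
\newcommand{\Fil}{\operatorname{Fil}}
\renewcommand{\phi}{\varphi}

\title{Non-commutative $q$-de Rham cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section*{Introduction.}

Recall that a smooth proper scheme over $\Z$ has one de Rham cohomology but infinitely many crystalline ones. For each prime $p$, the crystalline cohomology of the reduction modulo $p$ is the $p$-adic completion of the de Rham cohomology, and it comes with a Frobenius map that the de Rham complex does not show.

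Much of this survives when the scheme is replaced by an associative algebra or a DG category $\C$. The role of de Rham cohomology passes to periodic cyclic homology $HP(\C)$. An algebraic approach to the crystalline side was found by D.~Kaledin \cite{K1,K2}. It starts from the fact that the degree $0$ Tate cohomology of $\Z/p^m\Z$ in the $p^m$-th tensor power of a free module depends only on the reduction of the module modulo $p$. On the topological side, there is L.~Hesselholt's theory $TP$ \cite{He}. A.~Petrov and V.~Vologodsky \cite{PV} proved that for odd $p$, $TP$ of the reduction of $\C$ is the $p$-adic completion of $HP(\C)$. Another proof, also for odd $p$, is in \cite{DR}.

All these constructions see one prime at a time. In commutative geometry, one can do better. P.~Scholze \cite{Sch} conjectured that de Rham cohomology has a canonical deformation over $\Z[[q-1]]$, computed in coordinates by replacing $nx^{n-1}$ with $[n]_qx^{n-1}$, where $[n]_q=(q^n-1)/(q-1)$. It was constructed $p$-adically in \cite{BS}, and the gluing over all primes is carried out by F.~Wagner in \cite{W1}. Moreover, one can expand in $q$ around every root of unity. This leads to modules over the Habiro ring \cite{Ha}, constructed in \cite{GSWZ} for number fields, and in \cite{W1} for smooth schemes with the primes up to the dimension inverted. For a non-commutative $\C$, one gets a $q$-deformation from topological Hochschild homology over connective complex $K$-theory (see \cite{W2}, which builds on work of S.~Devalapurkar and A.~Raksit). However, this requires a lifting of $\C$ to that ring spectrum, and a DG category over $\Z$ does not come with one.

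\medskip

We show here that neither commutativity nor a lifting is needed. Theorem~\ref{main.thm} attaches to every DG category $\C$ over $\Z$ a functorial spectrum $qHP(\C)$ whose homotopy groups are $\Z[[q-1]]$-modules. If $\C$ is given by a smooth DG algebra with bounded homology, then at $q=1$ we get $HP(\C)$. At a primitive $p$-th root of unity, we get a spectrum filtered by copies of Hochschild homology.

For smooth and proper $\C$ over $\Z[1/N]$, Theorem~\ref{hab.thm} descends the deformation to a finitely generated projective module over the Habiro ring. Its fiber at $1$ is a lattice in periodic cyclic homology, and its fibers at all other roots of unity are lattices in Hochschild homology. With its expansions at these points, it determines the rational crystalline cohomology of $\C$ and its Frobenius map at every prime $p\nmid N$. No further primes are inverted. Along the way, we extend the theorem of Petrov and Vologodsky to $p=2$ for smooth algebras with bounded homology (Corollary~\ref{cris.corr}).

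The starting point is a version of Kaledin's observation for commutative ring spectra. The field $\F_p$ is obtained from $\Z[\zeta_p]$ by imposing the {\em multiplicative} relation $\zeta_p=1$, and the $p$-th tensor power sends $\zeta_p$ to $\zeta_p^p=1$. Since a multiplicative relation makes sense over the sphere spectrum, this remark is automatically coherent, for all $p$.

The local tools are not new. Relative topological Hochschild homology, with the Bott class inverted, is used as in \cite[Section 11]{BMS}. It was applied to smooth proper categories by K.~Matsumoto \cite{Mat}. The splitting by the automorphisms $q\mapsto q^g$ is modelled on \cite{BL}, the modules of Section~\ref{hab.sec} are modelled on Wach modules \cite{Be}, and the gluing follows the pattern of \cite{GSWZ,W1}.

We should also say plainly where we fall short. We obtain no Betti or $\ell$-adic cohomology for DG categories, and no information on the eigenvalues of Frobenius. The descent to the Habiro ring is proved for homology groups modulo torsion, not for complexes, and we do not compare it with Wagner's theory for schemes.

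\medskip

Section~\ref{pr.sec} collects the facts that we use. Section~\ref{loc.sec} deals with one prime and computes the example of a free algebra, where a $q$-deformation of Kaledin's Witt vectors appears. Section~\ref{glob.sec} puts the primes together, and Section~\ref{hab.sec} treats the other roots of unity.

\section{Preliminaries.}\label{pr.sec}

\subsection{Circle actions.}

Commutative ring spectra are $E_\infty$-rings. Tensor products, quotients and completions of spectra are derived. We write $X_\Q=X\otimes\Q$, and $X^\wedge_p$ for the $p$-completion. Let $\T$ be the circle, with cyclic subgroups $C_n$. If $\T$ acts on $X$, then $\T/C_p\cong\T$ acts on the Tate construction $X^{tC_p}$.

Let $B$ be a commutative ring spectrum with a $\T$-action and with homotopy in even degrees. Then $\pi_{-2}B^{h\T}$ contains Euler classes $t$ and $[n](t)$ of the standard character and of its $n$-th power, each unique up to a unit. For any equivariant $B$-module $X$, the spectrum $X^{h\T}$ is $t$-complete, and
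\begin{equation}\label{euler.eq}
\begin{aligned}
X^{h\T}/t&\cong X, & X^{h\T}/[n](t)&\cong X^{hC_n},\\
X^{h\T}[t^{-1}]&\cong X^{t\T}, & X^{t\T}/[p](t)&\cong X^{tC_p}.
\end{aligned}
\end{equation}
For $B=\Z$, we write $u$ for $t$, and we have $[n](u)=nu$. The map
\begin{equation}\label{orbit.eq}
X^{t\T}\to (X^{tC_p})^{h\T}
\end{equation}
is a $p$-completion if $X$ is bounded below \cite[Lemma II.4.2]{NS}. The same holds for any equivariant $\Z$-module $X$. Indeed, the target is then complete with respect to its Euler class $pu$, and modulo this class, both sides give $X^{tC_p}$.

We will also need the following result of \cite[Section 2]{AMN}.

\begin{prop}\label{amn.prop}
If $\pi_*B$ is moreover regular Noetherian of finite dimension, then every dualizable equivariant $B$-module $M$ lies in the thick subcategory generated by $B$. In particular, $M^{h\T}$ is perfect over $B^{h\T}$, and $(M\otimes_BX)^{h\T}\cong M^{h\T}\otimes_{B^{h\T}}X^{h\T}$ for any equivariant $B$-module $X$.\qed
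\end{prop}

\subsection{Hochschild homology.}

By a DG category we mean a small idempotent complete $\Z$-linear stable $\infty$-category. A DG algebra is identified with its category of perfect modules. We write $\C_p=\C\otimes\F_p$. An invariant is {\em localizing} if it sends exact sequences of DG categories to fiber sequences.

The functor $THH$ is a symmetric monoidal localizing invariant with values in equivariant $THH(\Z)$-modules. It has a multiplicative equivariant Frobenius map $\phi:THH(\C)\to THH(\C)^{tC_p}$ for each $p$ \cite{NS,AMN}. We have
$$
HH(\C)=THH(\C)\otimes_{THH(\Z)}\Z,\qquad TP(\C)=THH(\C)^{t\T},
$$
and $HC^-(\C)=HH(\C)^{h\T}$, $HP(\C)=HH(\C)^{t\T}$.

For a perfect field $k$ of characteristic $p$, we have by \cite[Section IV.4]{NS} and \cite[Section 6]{BMS}
\begin{equation}\label{bok.eq}
\pi_*THH(k)=k[\sigma],\qquad \pi_*THH(k)^{h\T}=W(k)[\sigma,t]/(\sigma t-p),
\end{equation}
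with $\sigma$ of degree $2$. The class $[p](t)$ is $pt$ up to a unit, and $\phi$ identifies $THH(k)[\sigma^{-1}]$ with $THH(k)^{tC_p}$.

\subsection{Cartier categories.}

\begin{defn}
A DG category $\C$ is {\em $p$-Cartier} if
$$
\phi:THH(\C_p)[\sigma^{-1}]\to THH(\C_p)^{tC_p}
$$
is an equivalence. It is {\em Cartier} if this holds for all $p$.
\end{defn}

The next lemma is a topological form of a comparison theorem of \cite{K3}.

\begin{lemma}\label{cart.le}
Assume that $\C_p$ is given by a smooth DG algebra $A$ over a perfect field $k$, with bounded homology. Then $\C$ is $p$-Cartier.
\end{lemma}

\begin{proof}
By \cite[Section 6]{KMN}, for any $A$-bimodule $M$ there is a natural map
$$
\phi_M:THH(A,M)\to THH(A,M^{\otimes_Ap})^{tC_p}.
$$
It equals $\phi$ for $M=A$, and it commutes with the trace isomorphisms $THH(A,M\otimes_{A'}M')\cong THH(A',M'\otimes_AM)$. Both sides are exact in $M$, so the bimodules for which the fiber of $\phi_M$ is bounded above form a thick subcategory. It suffices to show that this subcategory contains $A$. Since $A$ is smooth, it suffices to treat $M=A\otimes_kA$.

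By the trace property, we may replace $A$ with $k$, and $M$ with the underlying complex of $A$. This complex is bounded, so we may take $M=k[I]$ for a set $I$. Then $THH(k,M^{\otimes p})=THH(k)[I^p]$, and $C_p$ acts freely on $I^p$ outside the diagonal. Thus $\phi_M$ is the composition
$$
THH(k)[I]\to THH(k)^{tC_p}[I]\to (THH(k)[I])^{tC_p}.
$$
The fiber of the first map is bounded above. By \eqref{euler.eq} and \eqref{bok.eq}, we have $X^{tC_p}\cong(X/\sigma)^{t\T}$ for any equivariant $THH(k)$-module $X$. So the second map is the equivalence $k^{t\T}[I]\to(k[I])^{t\T}$.
\end{proof}

In particular, smooth proper DG categories over $\Z[1/N]$ are Cartier. So are smooth separated schemes of finite type over $\Z$, and finitely generated free algebras.

\section{One prime.}\label{loc.sec}

\subsection{The coefficient ring.}

Let $\Sp$ be the sphere spectrum, and let $\Sp_q=\Sp[q^{\pm1}]$ be the group ring of $\Z$, with the trivial $\T$-action. It has an augmentation to $\Sp=\Sp_q/(q-1)$ and endomorphisms $\psi_a:q\mapsto q^a$. We denote the cyclotomic polynomials by $\Phi_m$.

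Fix a prime $p$, and set
$$
O=\Z[\zeta_p],\qquad \Lambda=\Z_p[[q-1]],\qquad d=\Phi_p(q).
$$
Make $O$ an $\Sp_q$-algebra by $q\mapsto\zeta_p$. Then $O\otimes_{\Sp_q}\Sp=\F_p$. Let
$$
R=\big(THH(O)\otimes_{THH(\Sp_q)}\Sp_q\big)^\wedge_p.
$$
This is an equivariant commutative $THH(\Z)$-algebra, and
\begin{equation}\label{red.eq}
R\otimes_{\Sp_q}\Sp\cong THH(\F_p).
\end{equation}
The map $THH(\Sp_q)\to\Sp_q$ intertwines $\phi$ with the composition of $\psi_p$ and the canonical map $\Sp_q\to\Sp_q^{tC_p}$, naturally in the group $\Z$ (see \cite[Lemma IV.3.1]{NS} and \cite[Section 11.1]{BMS}). Therefore we obtain a $\psi_p$-semilinear equivariant ring map $\phi:R\to R^{tC_p}$, compatible with \eqref{red.eq}.

Choose an integer $g=g_p>1$ that generates $\F_p^\times$, with $g_2=3$. Then $\psi_g$ and the automorphism $\zeta_p\mapsto\zeta_p^g$ define an endomorphism $\gamma$ of the $THH(\Z)$-algebra $R$. It commutes with $\T$ and $\phi$. Its action on \eqref{red.eq} is canonically trivial, because the space of ring endomorphisms of $\F_p$ is a point. We denote by $X^{h\gamma}$ the homotopy equalizer of $\gamma$ and the identity.

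\begin{lemma}\label{R.le}
We have $\pi_*R=\Z_p[\zeta_p][\sigma]$ and $\pi_*R^{h\T}=\Lambda[\sigma,t]/(\sigma t-d)$. The class $\phi(\sigma)\in\pi_2R^{tC_p}$ is invertible.
\end{lemma}

\begin{proof}
We have $\pi_0R=\Z_p[\zeta_p]$, so $R$ and $R^{h\T}$ are $(p,q-1)$-complete. Their reductions modulo $q-1$ are even by \eqref{red.eq}. Hence both are even, $q-1$ acts injectively on their homotopy groups, and the quotients are given by \eqref{bok.eq}. Lifting $\sigma$ and $t$ gives the stated generators. By \eqref{euler.eq}, $\sigma t$ generates the kernel $(d)$ of $\Lambda\to\pi_0R$, so we can rescale $\sigma$ to get $\sigma t=d$.

Finally, $\pi_*R^{tC_p}$ is a quotient of $\Lambda[t^{\pm1}]$. Since $\Lambda$ is local, invertibility can be checked modulo $q-1$, where it is known.
\end{proof}

\subsection{Reduction modulo $p$.}

Treat $\Z^{tC_p}$ as a $THH(\Z)$-algebra via the composition $THH(\Z)\to THH(\Z)^{tC_p}\to\Z^{tC_p}$.

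\begin{prop}\label{kappa.prop}
For every prime $p$, there is an equivalence of equivariant commutative $THH(\Z)$-algebras
$$
\kappa:THH(\F_p)[\sigma^{-1}]\cong\Z^{tC_p}
$$
that fits into a commutative diagram of such algebras
\begin{equation}\label{kappa.dia}
\begin{CD}
R @>>> THH(\F_p) @>{\kappa}>> \Z^{tC_p}\\
@| @. @VVV\\
R @>{\phi}>> R^{tC_p} @>>> O^{tC_p}.
\end{CD}
\end{equation}
\end{prop}

\begin{proof}
The restriction of the bottom row to $\Sp_q$ is the composition
$$
\Sp_q\xrightarrow{\ \psi_p\ }\Sp_q\to O\to O^{tC_p}.
$$
Here $q$ goes to $\zeta_p^p=1\in O$. Since $O$ is discrete, the map to $O$ factors through the augmentation, and the space of such factorizations is contractible. So the factorization is compatible with $\T$ and $\gamma$. By \eqref{red.eq}, the bottom row then factors through a map $THH(\F_p)\to O^{tC_p}$ that commutes with $\T$ and $\gamma$.

As $\gamma$ acts trivially on the source, this is a map to $(O^{tC_p})^{h\gamma}$. Now $O\otimes\Z_p$ is the regular representation of $\F_p^\times$, so $\gamma-1$ is invertible on $(O/\Z)\otimes\Z_p$. Hence $(\Z^{tC_p})^{h\gamma}\to(O^{tC_p})^{h\gamma}$ is an equivalence. This gives the map $\kappa$ and the diagram.

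By Lemma~\ref{R.le}, $\kappa(\sigma)\neq0$. Since $\pi_*\Z^{tC_p}=\F_p[u^{\pm1}]$, the map $\kappa$ becomes an equivalence after inverting $\sigma$.
\end{proof}

For any equivariant $THH(\Z)$-module $X$, the Frobenius map of $\C$ induces a map
$$
c_X:THH(\C)\otimes_{THH(\Z),\phi}X^{tC_p}\to\big(THH(\C)\otimes_{THH(\Z)}X\big)^{tC_p}.
$$
For $X=\Z$, the equivalence $\kappa$ identifies its source with $THH(\C_p)[\sigma^{-1}]$. Taking $\T$-fixed points and using \eqref{orbit.eq}, we obtain a map of lax symmetric monoidal functors
\begin{equation}\label{c.eq}
H_p(\C):=\big(THH(\C_p)[\sigma^{-1}]\big)^{h\T}\to HP(\C)^\wedge_p.
\end{equation}

\begin{lemma}\label{c.le}
If $\C$ is $p$-Cartier, then \eqref{c.eq} is an equivalence.
\end{lemma}

\begin{proof}
The assumption says that $c_X$ is an equivalence for $X=THH(\F_p)$. The class $\sigma$ is equivariant, so the same holds for $X=THH(\F_p)/\sigma=\Z/p$. Thus $p$ is invertible on the cone of $c_\Z$. But this cone is a module over $\Z^{tC_p}$, where $p=0$.
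\end{proof}

\begin{corr}\label{cris.corr}
Let $k$ be a perfect field of any characteristic $p>0$. Let $A$ be a DG algebra over $W(k)$ such that $A/p$ is smooth over $k$ and has bounded homology. Then there is a natural multiplicative equivalence
$$
TP(A/p)^\wedge_p\cong HP(A/W(k))^\wedge_p.
$$
\end{corr}

\begin{proof}
The spectrum $THH(A/p)$ is bounded below, since $A/p$ is smooth and bounded. By Lemma~\ref{cart.le} and \eqref{orbit.eq}, $\phi$ identifies $H_p(A)$ with the left-hand side. Now apply Lemma~\ref{c.le}, and note that Hochschild homology over $\Z$ and over $W(k)$ agree modulo $p$.
\end{proof}

\subsection{The local deformation.}

\begin{defn}
For any DG category $\C$, let
$$
E_p(\C)=\Big(\big(THH(\C)\otimes_{THH(\Z)}R[\sigma^{-1}]\big)^\wedge_p\Big)^{h\T}.
$$
\end{defn}

This is a lax symmetric monoidal localizing invariant with values in $(p,q-1)$-complete $\Sp_q$-modules. It has a $\psi_g$-semilinear endomorphism $\gamma$, and $\pi_*E_p(\Z)=\Lambda[\sigma^{\pm1}]$.

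\begin{lemma}\label{E.le}
\begin{enumerate}
\item We have $E_p(\C)/(q-1)\cong H_p(\C)$, with the trivial action of $\gamma$.
\item The spectrum $E_p(\C)/d$ is the $p$-completed colimit of a natural increasing filtration with graded pieces $(HH(\C)\otimes O)^\wedge_p[-2n]$, $n\in\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim follows from \eqref{red.eq}. For the second, note that $d=\sigma t$. So by \eqref{euler.eq}, $E_p(\C)/d$ is the $p$-completion of $THH(\C)\otimes_{THH(\Z)}R[\sigma^{-1}]$. Filter $R[\sigma^{-1}]$ by the modules $\sigma^{-n}R$, and use $R/\sigma=O^\wedge_p$.
\end{proof}

\begin{remark}
For a smooth commutative ring $A$, this construction is the analog, over $\Lambda$, of the construction of Breuil--Kisin cohomology in \cite[Section 11]{BMS}. For its relation to the $p$-completed $q$-de Rham complex of $A$, see \cite{BS,W2}. We do not use this relation.
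\end{remark}

\subsection{Free algebras.}

A {\em necklace} in a finite set $S$ is a non-empty word in $S$ up to rotation. Denote by $e(w)$ the order of the group of rotations that fix a necklace $w$.

\begin{prop}
For the free algebra $A=\Z\langle S\rangle$, we have $\pi_0E_p(A)=\Lambda$, and $\pi_1E_p(A)$ is the $(p,q-1)$-completion of $\bigoplus_w\Lambda/[e(w)]_q$.
\end{prop}

\begin{proof}
The cyclic bar construction of the free monoid on $S$ is equivalent to the disjoint union of a point and of the orbits $\T/C_{e(w)}$. Therefore $E_p(A)$ is the completed sum of $E_p(\Z)$ and of the spectra $R[\sigma^{-1}]^{hC_{e(w)}}[1]$. Let $p^a$ be the $p$-part of $e(w)$. By \eqref{euler.eq}, the summand for $w$ has $\pi_0=0$ and $\pi_1=\Lambda/J_a$, where $J_a=(\sigma\cdot[p^a](t))$, provided that $J_a\neq0$.

We have $J_0=(d)$. The map $\phi:R^{h\T}\to(R^{tC_p})^{h\T}=R^{t\T}$ sends $\sigma$ to $t^{-1}$ and $[p^a](t)$ to $[p^{a+1}](t)$, up to units. Thus $J_{a+1}=d\,\phi(J_a)$, and so $J_a=([p^{a+1}]_q)=([e(w^p)]_q)$. It remains to index the summand by $w^p$ instead of $w$. If a necklace $w$ is not a $p$-th power, then $[e(w)]_q$ is a unit in $\Lambda$.
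\end{proof}

If $S$ has one element, this is the cohomology of the completed complex $x^n\mapsto[n]_qx^{n-1}dx$. In general, the necklaces of length $p^m$ and period $p^i$ each contribute $\Lambda/[p^{m-i}]_q$. At $q=1$, their sum becomes the decomposition of the polynomial Witt vectors $W_m(\F_p[S])$ given in \cite[Subsection 3.4]{K1}.

\section{All primes.}\label{glob.sec}

\subsection{A rational splitting.}

For a spectrum $X$, denote by $X[[q-1]]$ the $(q-1)$-completion of $X\otimes\Sp_q$. Let $\Sigma$ be a set of primes, and set
$$
E=\prod_{p\in\Sigma}E_p(\C),\qquad H=\prod_{p\in\Sigma}H_p(\C).
$$
Let $\widehat E$ be the $(q-1)$-completion of $E_\Q$, so that $\widehat E/(q-1)=H_\Q$.

\begin{lemma}\label{split.le}
The endomorphisms $\gamma$ of the factors induce an endomorphism of $\widehat E$. The projection $\widehat E\to H_\Q$ has a natural $\gamma$-invariant lax symmetric monoidal section, and this section induces an equivalence $H_\Q[[q-1]]\cong\widehat E$.
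\end{lemma}

\begin{proof}
Let $I$ be the fiber of $\Sp_q\to\Sp$, and let $I^n$ be its tensor powers over $\Sp_q$. The quotients $\Sp_q/I^n$ are the partial totalizations of the \v Cech conerve of $\Sp_q\to\Sp$ \cite[Section 2]{MNN}. So they form a tower of commutative rings on which the maps $\psi_a$ act. Hence $\gamma$ acts on
$$
\widehat E=\lim_n\Big(\prod_{p\in\Sigma}E_p(\C)/I^n\Big)_\Q.
$$
We have $I^j/I^{j+1}\cong\Sp$, and $\psi_a$ acts on it by $a^j$. By Lemma~\ref{E.le}(i), the $j$-th layer of the tower is therefore $H_\Q$, with $\gamma$ acting by the element $(g_p^j)_p$ of $\prod\Z_p$.

Let $j>0$. Then $g_p^j-1$ is non-zero for all $p$, and it is a $p$-adic unit for $p>j+1$. Thus $\gamma-1$ is invertible on the $j$-th layer. It follows that $\widehat E^{h\gamma}\to H_\Q^{h\gamma}$ is an equivalence. Since $\gamma$ acts trivially on $H_\Q$, we get the section as the composition
$$
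H_\Q\to H_\Q^{h\gamma}\cong\widehat E^{h\gamma}\to\widehat E.
$$
Its completed $\Sp_q$-linear extension is the identity modulo $q-1$, hence an equivalence.
\end{proof}

\subsection{The global deformation.}

\begin{theorem}\label{main.thm}
There is a lax symmetric monoidal localizing invariant $qHP$ of DG categories over $\Z$, with values in $(q-1)$-complete $\Sp_q$-modules, and a natural multiplicative map
\begin{equation}\label{spec.eq}
qHP(\C)/(q-1)\to HP(\C),
\end{equation}
with the following properties.
\begin{enumerate}
\item If $\C$ is Cartier, then \eqref{spec.eq} is an equivalence, and the $(q-1)$-completion of $qHP(\C)_\Q$ is $HP(\C)_\Q[[q-1]]$. In particular,
$$
\pi_*qHP(\Z[1/N])\cong\Z[1/N][[q-1]][u^{\pm1}].
$$
\item For all $\C$ and $p$, we have $qHP(\C)^\wedge_p\cong E_p(\C)$.
\item For all $\C$ and $p$, the spectrum $qHP(\C)/\Phi_p(q)$ is the $p$-completed colimit of a natural filtration with graded pieces $(HH(\C)\otimes\Z[\zeta_p])^\wedge_p[-2n]$, $n\in\Z$.
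\item On smooth proper DG categories over $\Z[1/N]$, $qHP$ is a symmetric monoidal functor to perfect $qHP(\Z[1/N])$-modules.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Sigma$ be the set of all primes. Use \eqref{c.eq} to form the fiber product
$$
G=HP(\C)\times_{\prod_pHP(\C)^\wedge_p}H.
$$
The fiber of $G\to H$ is that of $HP(\C)\to\prod_pHP(\C)^\wedge_p$, so it is rational. Thus $G=H\times_{H_\Q}G_\Q$. Define $qHP(\C)$ by the cartesian square
$$
\begin{CD}
qHP(\C) @>>> E\\
@VVV @VVV\\
G_\Q[[q-1]] @>>> \widehat E,
\end{CD}
$$
where the bottom map comes from Lemma~\ref{split.le}. The three other corners are $(q-1)$-complete lax symmetric monoidal localizing invariants, and the maps between them are multiplicative. So $qHP$ has the same properties.

Reducing modulo $q-1$ gives $qHP(\C)/(q-1)=G$, and the projection to $HP(\C)$ is the map \eqref{spec.eq}. It is an equivalence for Cartier $\C$ by Lemma~\ref{c.le}. The right-hand vertical map becomes an equivalence after rationalization and $(q-1)$-completion. This proves (i).

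The bottom row is rational, which gives (ii). The spectrum $qHP(\C)/\Phi_p$ is complete with respect to the ideal $(q-1,\Phi_p)$, and this ideal contains $p$. So it equals $E_p(\C)/d$, and (iii) is Lemma~\ref{E.le}(ii).

In (iv), $HH(\C)$ is dualizable over $\Z[1/N]$. By Proposition~\ref{amn.prop}, $HP(\C)$ is perfect and satisfies the K\"unneth formula. By (i) and completeness, $\pi_*qHP(\C)$ is then finitely generated over the regular ring $\Z[1/N][[q-1]][u^{\pm1}]$, so $qHP(\C)$ is perfect. Both sides of the K\"unneth map are therefore $(q-1)$-complete, and the map is an equivalence modulo $q-1$.
\end{proof}

\section{Roots of unity.}\label{hab.sec}

\subsection{The statement.}

Fix $N\geq1$. For a product $f$ of cyclotomic polynomials, with repetitions allowed, let $A_f=\Z[1/N][q]/f$. The {\em Habiro ring} is $\Hb=\lim_fA_f$. Let $B_m=\lim_n\Q[q]/\Phi_m^n$ be the ring of power series at a primitive $m$-th root of unity.

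Let $\C$ be smooth and proper over $\Z[1/N]$. Fix an integer $i$, and let $D=HP_i(\C_\Q)$. By Kaledin's degeneration theorem \cite{K4} (see also \cite{Ma}), $HC^-_*(\C_\Q)$ is free over $\Q[u]$. So the finite filtration $\Fil^jD=u^jHC^-_{i+2j}(\C_\Q)$ has graded pieces $HH_{i+2j}(\C_\Q)$. Define lattices $L_m\subset D\otimes B_m[\Phi_m^{-1}]$ by
$$
L_1=D\otimes B_1,\qquad L_m=\sum_j\Phi_m^{-j}\Fil^jD\otimes B_m,\quad m>1.
$$

\begin{theorem}\label{hab.thm}
There are finitely generated projective $\Hb$-modules $\Hb P_i(\C)$, functorial in smooth proper DG categories $\C$ over $\Z[1/N]$, with the following properties.
\begin{enumerate}
\item For every $m$, there is a natural isomorphism $\Hb P_i(\C)\otimes_\Hb B_m\cong L_m$. Thus the fiber at $q=1$ is a lattice in $HP_i(\C_\Q)$, and the fiber at a root of unity $\zeta\neq1$ is a lattice in $\bigoplus_jHH_{i+2j}(\C_\Q)\otimes\Q(\zeta)$.
\item For every $p\nmid N$, $\Hb P_i(\C)\otimes_\Hb\Z_p[[q-1]]$ is the reflexive hull of $\pi_iE_p(\C)$. The module $\Hb P_i(\C)$ and the isomorphisms in {\normalfont(i)} determine $TP_i(\C_p)[1/p]$ with its Frobenius map.
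\item If $HP_*(\C)$ has no torsion, then the $(q-1)$-completion of $\Hb P_i(\C)$ is $\pi_iqHP(\C)$.
\item There are natural isomorphisms
$$
\bigoplus_{a=0,1}\Hb P_a(\C)\otimes_\Hb\Hb P_{i-a}(\C')\cong\Hb P_i(\C\otimes\C').
$$
\end{enumerate}
\end{theorem}

The theorem also applies to a smooth proper category over $\mathcal O_K[1/N]$, where $K$ is a number field whose discriminant divides $N$, since such a category is smooth and proper over $\Z[1/N]$.

\subsection{Local lattices.}

Fix $p\nmid N$, and let $T=THH(\C)\otimes_{THH(\Z)}R$. This is a dualizable $R$-module. By Proposition~\ref{amn.prop} and Lemma~\ref{R.le}, $T^{h\T}$ is perfect over $R^{h\T}$, and $E_p(\C)=T^{h\T}[\sigma^{-1}]$. Set
$$
W=\pi_iT^{h\T}[\sigma^{-1}],\qquad P=\pi_iT^{h\T}[t^{-1}].
$$
These are finitely generated $\Lambda$-modules with a semilinear action of $\gamma$. Since $\sigma t=d$, we have $W[1/d]=P[1/d]$. Denote by $\phi$ also the finite flat endomorphism $q\mapsto q^p$ of $\Lambda$.

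\begin{lemma}\label{F.le}
The Frobenius map $T\to T^{tC_p}$ induces a $\gamma$-equivariant isomorphism $F:\phi^*W\cong P$.
\end{lemma}

\begin{proof}
Taking $\T$-fixed points and inverting $\sigma$, we obtain a map
$$
E_p(\C)\otimes_{\Sp_q,\psi_p}\Sp_q\to T^{t\T}
$$
of $(q-1)$-complete spectra. Modulo $q-1$, it is the map $\phi:H_p(\C)\to TP(\C_p)$, which is an equivalence by Lemma~\ref{cart.le}.
\end{proof}

For $k\geq0$, let $\Lambda_k$ be the completion of $\Lambda[1/p]$ at $\Phi_{p^k}$. This is a discrete valuation ring; denote its fraction field by $K_k$. The map $\phi$ induces maps $\Lambda_k\to\Lambda_{k+1}$ that send a uniformizer to a uniformizer. Lemma~\ref{split.le} for $\Sigma=\{p\}$ and Lemma~\ref{c.le} give a $\gamma$-equivariant isomorphism
$$
\iota_0:W\otimes_\Lambda\Lambda_0\cong D\otimes_\Q\Lambda_0,
$$
where $\gamma$ acts trivially on $D$. Define inductively
$$
\iota_{k+1}=\phi^*(\iota_k)\circ F^{-1}:W\otimes_\Lambda K_{k+1}\cong D\otimes_\Q K_{k+1}.
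$$

\begin{prop}\label{latt.prop}
For every $k\geq1$, the module $W\otimes\Lambda_k$ is free, and $\iota_k$ identifies it with $\sum_j\Phi_{p^k}^{-j}\Fil^jD\otimes\Lambda_k$.
\end{prop}

\begin{proof}
For $k\geq2$, $d$ is invertible in $\Lambda_k$, so the claim for $k$ is the pullback of the claim for $k-1$. Thus we may assume that $k=1$.

Let $X=R[1/p]$. Then $\pi_*X^{h\T}=\pi_*R^{h\T}\otimes_\Lambda\Lambda_1$. Since $THH(\Z)_\Q=\Q$, we have $T\otimes_RX=HH(\C_\Q)\otimes_\Q X$. Applying Proposition~\ref{amn.prop} to $R$ and to $\Q$, and using the freeness of $HC^-_*(\C_\Q)$, we get a $\gamma$-equivariant isomorphism
$$
\pi_*T^{h\T}\otimes_\Lambda\Lambda_1\cong HC^-_*(\C_\Q)\otimes_{\Q[u]}\Lambda_1[\sigma,t]/(\sigma t-d).
$$
Here $u$ is a unit multiple of $t$. Inverting $t$ gives an isomorphism $\theta:P\otimes\Lambda_1\cong D\otimes\Lambda_1$. Inverting $\sigma$ shows that $W\otimes\Lambda_1$ is free and spanned by the subspaces $\sigma^{-j}HC^-_{i+2j}(\C_\Q)$. Since $\sigma^{-1}=t/d$, we conclude that
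$$
\theta(W\otimes\Lambda_1)=\sum_jd^{-j}\Fil^jD\otimes\Lambda_1.
$$

It remains to prove that $\theta=\iota_1$. Both are $\gamma$-equivariant isomorphisms $P\otimes\Lambda_1\to D\otimes\Lambda_1$, and $P$ is generated by the elements $\phi(x)$, $x\in W$. Modulo $d$, the element $\theta(\phi(x))$ is the image of $x$ under the map induced by the bottom row of \eqref{kappa.dia}. The element $\iota_1(\phi(x))$ is, modulo $d$, the image of $x$ under \eqref{c.eq}, that is, under the map induced by the top row. Since the diagram commutes, $\theta\circ\iota_1^{-1}-1$ is a $\gamma$-invariant matrix with entries in $d\Lambda_1$.

But $\Lambda_1=\Q_p(\zeta_p)[[\ell]]$ with $\ell=\log(q^p)$. The automorphism $\gamma^{p-1}$ fixes $\Q_p(\zeta_p)$ and multiplies $\ell$ by $g^{p-1}$, which is not a root of unity. Hence the matrix vanishes.
\end{proof}

Let $\overline W$ be the reflexive hull of $W$. It is free, since $\Lambda$ is a regular local ring of dimension $2$. We have $\overline W\otimes\Lambda_k=W\otimes\Lambda_k$ for all $k\geq0$. We also need its modification at $q=1$,
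$$
W'=\Big\{x\in\overline W[(q-1)^{-1}]\ \Big|\ \iota_0(x)\in\sum_j(q-1)^{-j}\Fil^jD\otimes\Lambda_0\Big\}.
$$
This module is finitely generated and is the intersection of its localizations at primes of height $1$, so it is free as well. For $W'$, the conclusion of Proposition~\ref{latt.prop} holds for all $k\geq0$.

Choose a basis $\{e_a\}$ of $D$ and integers $j_a$ such that $\Fil^jD$ is spanned by the $e_a$ with $j_a\geq j$.

\begin{lemma}\label{large.le}
\begin{enumerate}
\item If $HP_*(\C)$ has no $p$-torsion, then $W$ is free, and $W/(q-1)=HP_i(\C)\otimes\Z_p$.
\item Fix $n\geq1$. For all but finitely many $p$, the module $\overline W/(q-1)^n$ has a basis that goes to $\{e_a\}$ under $\iota_0$, and $W'/(q-1)^n$ has a basis that goes to $\{(q-1)^{-j_a}e_a\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the connecting maps of the tower $E_p(\C)/I^n$ take values in torsion-free groups. They vanish rationally by Lemma~\ref{split.le}, so they vanish. This implies the claim.

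For (ii), let $h=\max|j_a|$ and $n'=n+2h$. Assume that $p>n'$, that $HP_*(\C)$ has no $p$-torsion, and that $\{e_a\}$ is a basis of $HP_i(\C)\otimes\Z_p$. This excludes finitely many primes. Then $g^j-1$ is a unit for $0<j<n'$, so each $e_a$ has a unique $\gamma$-invariant lift to $W/(q-1)^{n'}$. Lift it further to $\widetilde e_a\in W$. These elements form a basis of $W$. Invariant lifts are also unique rationally, so $\iota_0(\widetilde e_a)\equiv e_a$ modulo $(q-1)^{n'}$.

It follows that $\iota_0((q-1)^{-j_a}\widetilde e_a)$ is congruent to $(q-1)^{-j_a}e_a$ modulo $(q-1)^n\iota_0(W'\otimes\Lambda_0)$. So the elements $(q-1)^{-j_a}\widetilde e_a$ form a basis of $W'$ at every prime of height $1$, hence a basis of $W'$.
\end{proof}

\subsection{Gluing.}

We need one more standard fact.

\begin{lemma}\label{lim.le}
Let $M_f$ be projective $A_f$-modules of rank $r$, with compatible isomorphisms $M_{ff'}/f\cong M_f$. Then $M=\lim_fM_f$ is a finitely generated projective $\Hb$-module, and $M/f=M_f$.
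\end{lemma}

\begin{proof}
We claim that any generators $x_1,\dots,x_{r+1}$ of $M_f$ lift to generators of $M_{ff'}$. Let $U\subset\operatorname{Spec}A_{ff'}$ be the open subset where $f\neq0$. It has dimension at most $1$. By the Chinese remainder theorem, a lift of $x_j$ can be prescribed arbitrarily at finitely many closed points of $U$.

For $j\leq r$, choose the lifts inductively so that $x_1,\dots,x_j$ have rank at least $j-1$ on $U$, and rank $j$ outside a finite set. To do this, take $x_j$ outside the span of the previous lifts at the previous exceptional points, and at one further point of each component of $U$. Finally, take $x_{r+1}$ outside the span at the remaining exceptional points. This proves the claim.

Along a cofinal sequence of polynomials starting with $f=1$, we thus get compatible surjections $A_f^{r+1}\to M_f$. Their splittings can be lifted step by step, since the modules are projective. So $M$ is the image of an idempotent matrix over $\Hb$. It remains to note that $\Hb/f=A_f$.
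\end{proof}

\begin{proof}[Proof of Theorem~\ref{hab.thm}]
For $p\nmid N$ and $c$ prime to $p$, let $\Lambda_{p,c}$ be the completion of $\Z[q]$ at $(p,\Phi_c)$. Treat it as a $\Lambda$-algebra via $q\mapsto q^c$, and set
$$
W_{p,1}=\overline W,\qquad W_{p,c}=W'\otimes_\Lambda\Lambda_{p,c},\quad c>1.
$$
If $m=cp^k$, then $\Phi_{p^k}(q^c)$ has a simple zero at the primitive $m$-th roots of unity. So by Proposition~\ref{latt.prop} and the definition of $W'$, the pullback of $\iota_k$ identifies the $\Phi_m$-adic completions of $W_{p,c}[1/p]$ and of $L_m\otimes\Q_p$.

Now fix $f$. We have finite product decompositions
$$
A_f\otimes\Q=\prod_mB_m/f,\qquad A_f\otimes\Z_p=\prod_c\Lambda_{p,c}/f.
$$
Let $V_f=\prod_mL_m/f$. The identifications above make $M_{f,p}=\prod_cW_{p,c}/f$ a lattice in $V_f\otimes\Q_p$, free over $A_f\otimes\Z_p$.

For almost all $p$, no $m$ with $\Phi_m\mid f$ is divisible by $p$, so only $\iota_0$ is involved. By Lemma~\ref{large.le}(ii), for almost all $p$ the lattice $M_{f,p}$ is then spanned by the elements $e_a$ of the factor $m=1$ and the elements $(q^m-1)^{-j_a}e_a$ of the factors $m>1$. These elements of $V_f$ do not depend on $p$. Therefore
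$$
M_f=\{v\in V_f\mid v\in M_{f,p}\text{ for all }p\nmid N\}
$$
is a $\Z[1/N]$-lattice in $V_f$, with $M_f\otimes\Z_p=M_{f,p}$. It is a projective $A_f$-module, and $M_{ff'}/f=M_f$, since both statements can be checked after tensoring with each $\Z_p$. Set $\Hb P_i(\C)=\lim_fM_f$. The construction is functorial, since the basis $\{e_a\}$ does not enter the definition of $M_f$. Lemma~\ref{lim.le} gives projectivity, property (i), and the first claim of (ii).

The isomorphisms in (i) for $m=1$ and $m=p$ recover $\iota_0$ and $\iota_1$. Hence they recover $F=\iota_1^{-1}\circ\phi^*(\iota_0)$ as a map $\phi^*\overline W[1/d]\to\overline W[1/d]$. Its reduction modulo $q-1$ is the Frobenius map of $TP_i(\C_p)[1/p]$. This proves (ii).

In (iii), the argument of Lemma~\ref{large.le}(i) shows that $\pi_i(qHP(\C)/I^n)$ is a lattice in $L_1/(q-1)^n$. By the cartesian square that defines $qHP$, its $p$-completion is $W/(q-1)^n$, embedded by $\iota_0$. So it is $M_f$ for $f=(q-1)^n$, and we pass to the limit.

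For (iv), note that $E_p$ satisfies the K\"unneth formula by Proposition~\ref{amn.prop}. After localization at a prime of $\Lambda$ of height $1$, any perfect $E_p(\Z)$-module is a sum of shifts of free modules and of cones of powers of a uniformizer. So the product map on homotopy groups is an isomorphism modulo torsion at every such prime, and it induces an isomorphism of reflexive hulls. The maps $\iota_k$ are multiplicative, and so is the filtration $\Fil$, because $HC^-_*(\C_\Q)$ is free. Thus the K\"unneth formula holds for $W'$ and $L_m$, hence for $M_f$ and for the limit.
\end{proof}

\begin{exa}
Let $\C$ be given by $A=\mathcal O_K[1/N]$, \'etale over $\Z$, and let $i=0$. Then $D=K$, with the trivial filtration, and $W=(A\otimes\Z_p)[[q-1]]$. The map $\phi$ acts on the coefficients by the Frobenius automorphism $\phi_p$ of $A\otimes\Z_p$, so $\iota_k$ acts on them by $\phi_p^{1-k}$. An element of $\Hb P_0(\C)$ is thus a family of power series $s_m$ at the roots of unity such that, for $p\nmid N$, the $p$-adic re-expansion of $s_m$ is $\phi_p(s_{pm})$. This is the gluing rule of \cite{GSWZ}.
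\end{exa}

\end{document}
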